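\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\it $\bullet$ #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Large K\'arm\'an Vortex Patch Streets and their limiting corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

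\begin{document}

\begin{abstract}
We continue the K\'arm\'an Vortex Street of vortex patches beyond the regime of small cores. For the Euler, quasi--geostrophic shallow water and generalized surface quasi--geostrophic ($\beta<1$) equations, and for every stagger, the point vortex street belongs to a global connected family of translating patches. For the Euler equations and the two classical staggers we determine how the family ends. It accumulates at a street of positive area whose boundary is analytic except at finitely many corners, and we find the angles and the positions of these corners.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Behind an obstacle in a uniform stream, vorticity often arranges itself into two rows of vortices of opposite signs that drift at a common speed. Von K\'arm\'an \cite{Karman} modelled this pattern with point vortices. Saffman and Schatzman \cite{SS} replaced the points by vortex patches and computed the resulting families numerically. These families extend far from the point vortices and end with singular shapes. In the computations of Luzzatto-Fegiz and Williamson \cite{LW}, staggered streets end either with ``cat's eyes'' or with teardrops, and the two regimes are separated by a street whose vortices have three corners.

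We study these structures for the equation
\begin{equation}\label{eq}
\partial_tq+v\cdot\nabla q=0,\qquad v=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi),\qquad \psi=G*q,
\end{equation}
in $\R^2$, where $G$ is one of the kernels
\begin{equation}\label{kernels}
-\frac1{2\pi}\ln|x|,\qquad \frac1{2\pi}K_0(\lambda|x|)\quad(\lambda>0),\qquad |x|^{-\beta}\quad(0<\beta<1).
\end{equation}
They give the Euler, the quasi--geostrophic shallow water (QGSW) and the generalized surface quasi--geostrophic (gSQG) equations. We put $\beta=0$ in the first two cases. Other normalizations of $G$ only rescale or reverse time.

Fix a period $l>0$ and write $kl$ for the point $(kl,0)$. Given $z=(a,h)\notin l\Z$, the {\it point street} with stagger $a$ and width $h$ is
$$
\sum_{k\in\Z}\delta_{z/2+kl}-\sum_{k\in\Z}\delta_{-z/2+kl}.
$$
It translates with a constant velocity. For the Euler equations this velocity is horizontal when $a=0$ or $a=\frac l2$, with speed $V_0=\frac1{2l}\coth\frac{\pi h}l$ or $V_0=\frac1{2l}\tanh\frac{\pi h}{l}$ respectively. A bounded open set $D$ is a {\it street} with velocity $V$ if the sets $\pm D+kl$ are pairwise disjoint and
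$$
q_0=\frac1{|D|}\sum_{k\in\Z}\left(\one_{D+kl}-\one_{-D+kl}\right)
$$
gives a weak solution $q_0(x-Vt)$ of \eqref{eq}. Its width is twice the height of the centroid of $D$. The street is {\it regular} if $\partial D$ is a $C^1$ Jordan curve, the patches have disjoint closures, and $v-V$ does not vanish on $\partial D$. We always write $|D|=\pi\eps^2$.

Following the method of Hmidi and Mateu \cite{HM}, Garc\'ia \cite{Garcia} proved that streets exist for the three kernels \eqref{kernels} when $a\in\{0,\frac l2\}$, $h\ne0$ and $\eps$ is small. Keady \cite{Keady} had studied the case $a=0$ in a strip of finite height. Cao, Qin, Zhan and Zou \cite{CQZZ} constructed concentrated streets with $C^1$ profiles and arbitrary stagger. Jeong, Qin and Woo \cite{JQW} obtained small Euler patch streets as energy maximizers, including slightly tilted ones, and proved a conditional stability result. They point out that the existing rigorous results concern small cores only. For hollow vortices, which solve a different free boundary problem, Oikonomou and Walsh \cite{OW} constructed global curves of streets.

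Global branches of patches are known for rotating patches \cite{HMW} and for vortex pairs \cite{GH}. Their limiting shapes are expected to have right angles \cite{Overman}, and Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of a Lipschitz rotating patch are of this type. Singular patches have been constructed by direct methods: the Sadovskii pair in \cite{CJS,HT}, and rotating patches with corners by Huang, Tong and Zheng \cite{HTZ}. Whether the branches of \cite{HMW,GH} reach such patches remains open, see \cite{HTZ,QZ}.

Our first result removes the restrictions on $a$ and $h$ from the theorem of \cite{Garcia} and continues the solutions globally. The topology is described in Section \ref{Sec-setting}.

\begin{theo}\label{Th1}
Let $G$ be one of the kernels \eqref{kernels}, $l>0$ and $z\notin l\Z$. There is a connected set $\cC$, consisting of the point street and of regular streets $D$ with centroid $z/2$, such that
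$$
\sup_{\cC}\eps=+\infty\qquad\text{or}\qquad \inf_{\cC}\ \eps^{1+\beta}\min_{\partial D}|v-V|=0 .
$$
The curves $\partial D$ are $C^{1,\alpha}$ for all $\alpha<1-\beta$, and they are analytic for the Euler and QGSW equations. If $a\in\{0,\frac l2\}$, the set $\cC$ can be chosen so that $D$ has a vertical axis of symmetry and $V$ is horizontal.
\end{theo}

By connectedness, $\cC$ contains streets of every area below $\sup_\cC|D|$. The quantity in the second alternative has a positive limit at the point street. For the classical Euler streets we resolve the alternative and identify the limit. This is our main result.

\begin{theo}\label{Th2}
Consider the Euler equations with $l>0$, $h>0$ and $a\in\{0,\frac l2\}$. In each of the three cases below there is a connected set $\cC$, consisting of the point street and of regular streets with analytic boundary, on which $\diam D$ is bounded. A sequence in $\cC$ converges to a street $D$ of positive area: the characteristic functions converge in $L^1$ and the velocities converge uniformly. The boundary of this limiting street is analytic except at a finite nonempty set of corners, where $v=V$.
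\begin{enumerate}
\item Let $h\ge h_0l$, where $h_0$ is an absolute constant. All streets of $\cC$ have width $h$. The limit is a Jordan domain with exactly two corners. They are right angles, and $D$ touches its neighbours $D\pm l$ there.
\item Let $a=0$ and let $h$ be arbitrary. All streets of $\cC$ have width $h$. The limit is either as in (1), or it is a Jordan domain that shares a horizontal segment with $-D$ and whose only corners are the two ends of this segment. These are right angles, unless the segment has length $l$, in which case they equal $\frac\pi4$.
\item Let $a=\frac l2$ and let $h$ be arbitrary. All streets of $\cC$ have the speed $V_0$ of the point street. All corners of the limit are right angles. Either $D$ has a neck, that is, two pieces of $D$ meet at a corner on its axis of symmetry, or $D$ is a Jordan domain of one of the following types:
\begin{itemize}
\item a teardrop, with one corner at the lower tip;
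\item a cat's eye, with two corners at which $D$ touches $D\pm l$;
\item a domain with all three of these corners, which touches the opposite row.
\end{itemize}
\end{enumerate}
\end{theo}

The three Jordan shapes in (3) are those found numerically in \cite{LW}. We have not been able to exclude necks in (3), nor to treat narrow staggered streets at fixed width. For oblique streets and for the other two kernels we do not identify the limit. We do not show that $\cC$ is a curve, and we do not treat $\beta\ge1$.

Let us describe the proofs. The unknown is the stream function, and the patch is recovered as a component of a superlevel set. No parametrization of the boundary is needed, and the degree argument of Rabinowitz \cite{Rab} gives Theorem \ref{Th1}. As in \cite{HMW,GH}, a monotonicity property persists along the family. The main difficulty in Theorem \ref{Th2} is to prevent the patches from becoming infinitely long or collapsing to sheets. We exclude this with two momentum identities and a stability inequality that follows from monotonicity. The Saint-Venant inequality, used as in \cite{GPSY}, then shows that small patches are almost discs. The corners are found by blow-up, in the spirit of \cite{MW,ASW,WZZ}. They are counted by a nodal line argument of the type used in \cite{CC}, applied to the angular derivative of the stream function.

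Section \ref{Sec2} treats the general models and proves Theorem \ref{Th1}. Section \ref{Sec3} contains the a priori estimates for the Euler equations, and Section \ref{Sec4} proves Theorem \ref{Th2}. The appendices collect properties of the kernels and the results that we quote. We denote the unit disc by $\D$ and the disc with centre $z$ and radius $r$ by $B_r(z)$.

\section{K\'arm\'an Vortex Patch Streets in general models}\label{Sec2}

\subsection{Scaling the equation}
The periodic kernel
$$
\cG(x)=G(x)+\sum_{k\ge1}\big(G(x-kl)+G(x+kl)-2G(kl)\big)
$$
is $l$--periodic in $x_1$ and even in each variable. The stream function of $q_0$ and the relative stream function are
$$
\psi(x)=\frac1{|D|}\int_D\big(\cG(x-y)-\cG(x+y)\big)\,dy,\qquad \Psi=\psi-V_1x_2+V_2x_1 .
$$
The function $\Psi$ is odd and changes by a constant under translation by $l$. Hence a $C^1$ Jordan domain with disjoint copies is a street as soon as $\Psi$ equals a constant $c$ on $\partial D$. In that case $\int_D\nabla\Psi=0$, and since $\nabla\cG$ is odd,
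\begin{equation}\label{V}
V=-\frac1{|D|^2}\int_D\int_D\nabla^\perp\cG(x+y)\,dx\,dy .
\end{equation}

We look for $D=p+\eps\Omega$ with $0\in\Omega$. Let $G_0=-\frac1{2\pi}\ln|\cdot|$ if $\beta=0$, and $G_0=G$ otherwise. Put $\cK_\eps(\xi)=\eps^{1+\beta}\nabla\cG(\eps\xi)$ for $\eps>0$, and $\cK_0=\nabla G_0$. Define $\phi$ by $\phi(0)=0$ and
$$
\nabla\phi(\xi)=\int_\Omega\big(\cK_\eps(\xi-\eta)-\cK_\eps(\xi+\eta+2p/\eps)\big)\,d\eta,
$$
where the second term is omitted if $\eps=0$. When $|\Omega|=\pi$ and $\eps>0$, the function $\phi$ equals $\pi\eps^\beta\psi(p+\eps\xi)$ up to a constant. The next lemma is proved in Appendix \ref{ApA}.

\begin{lem}\label{Lem-phi}
Let $0\le\eps\le M$, let $\Omega$ be bounded and open with $|\Omega|\le M$, and assume that the sets $\pm(p+\eps\Omega)+kl$ are pairwise disjoint. Then:
\begin{enumerate}
\item $\|\nabla\phi\|_{C^{0,\alpha}(\R^2)}\le C(M,\alpha)$ for $0<\alpha<1-\beta$.
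\item $\Delta\phi<0$ in $\Omega$.
\item If $(\eps_n,p_n,\Omega_n)$ satisfy the same hypotheses, $\eps_n\to\eps$, $p_n\to p$, and $\one_{\Omega_n}\to\one_\Omega$ in $L^1$ with $\Omega_n$ in a fixed disc, then $\nabla\phi_n\to\nabla\phi$ locally uniformly.
\end{enumerate}
\end{lem}

\subsection{Functional setting of the problem}\label{Sec-setting}
Let $\cX$ be the Banach space of functions $u\in C^1(\R^2)$ for which
$$
\|u\|_\cX=|u(0)|+\sup_\xi\frac{|\nabla u(\xi)|}{1+|\xi|}<\infty .
$$
A set on which $|u(0)|+\|\nabla u\|_{C^{0,\alpha}(\R^2)}$ is bounded is relatively compact in $\cX$. Let $\cO$ be the set of $(\eps,u,p)\in[0,\infty)\times\cX\times\R^2$ such that:
\begin{itemize}
\item $u(0)>0$, and the component $\Omega$ of $\{u>0\}$ containing $0$ is the interior of a Jordan curve on which $\nabla u\ne0$;
\item the compact sets $\pm(p+\eps\overline\Omega)+kl$ are pairwise disjoint.
\end{itemize}
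By the Implicit Function Theorem, $\cO$ is relatively open and $\partial\Omega$ depends continuously on $u$ as a $C^1$ curve. For a constant $\kappa>0$ to be fixed below, we define on $\cO$
$$
\cT(\eps,u,p)=\Big(\phi-\xi\cdot\nabla\phi(0)+u(0)+\kappa(\pi-|\Omega|),\ p-\Phi\Big),\qquad
\Phi=p+\frac{\eps}{|\Omega|}\int_\Omega\xi\,d\xi-\frac z2 .
$$
By Lemma \ref{Lem-phi}, $\cT$ is continuous, and each point of $\cO$ has a neighbourhood with relatively compact image.

A {\it solution} is a point of $\cO$ with $\cT(\eps,u,p)=(u,p)$. Evaluating at $\xi=0$ gives $|\Omega|=\pi$. If $\eps>0$, then $u(\xi)=\pi\eps^\beta(\Psi(p+\eps\xi)-c)$ with $V=v(p)$. Hence $D=p+\eps\Omega$ is a regular street with centroid $z/2$, and
$$
m:=\min_{\partial\Omega}|\nabla u|=\pi\eps^{1+\beta}\min_{\partial D}|v-V| .
$$

We use two variants of this setting. If $a\in\{0,\frac l2\}$, we may restrict to $p_1=\frac a2$ and to $u$ even in $\xi_1$. These conditions are preserved by $\cT$, and they make $V$ horizontal. We call this the {\it symmetric setting}. For the Euler equations with $a=\frac l2$ and $h>0$, we may in addition replace $\Phi$ by the scalar
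\begin{equation}\label{speed}
\Phi=-\frac1{|\Omega|^2}\int_\Omega\int_\Omega\partial_2\cG\big(2p+\eps(\xi+\eta)\big)\,d\xi\,d\eta-V_0 .
\end{equation}
By \eqref{V}, this fixes the speed instead of the width. At $\eps=0$ it reduces to $\frac1{2l}\tanh\frac{2\pi p_2}{l}-V_0$, which is strictly increasing and vanishes at $p_2=\frac h2$. The rest of this section applies to all three settings.

Let $u_0$ be the radial function $G_0*\one_\D$ minus its value on $\partial\D$. We identify $(0,u_0,z/2)$ with the point street.

\begin{pro}\label{Prop-index}
The point street is the only solution with $\eps=0$. If $\kappa$ is large, its Leray--Schauder index as a fixed point of $\cT(0,\cdot,\cdot)$ is $1$.
\end{pro}
\begin{proof}
At $\eps=0$ the equations for $u$ and $p$ decouple. The equation for $p$ has the only solution $z/2$, with index $1$. Write the equation for $u$ as $u=\cT_0(u)$.

\step{First step: Uniqueness}
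A solution has the form $u=G_0*\one_\Omega-W\cdot\xi-c$. Integrating $\nabla u$ over $\Omega$ gives $W=0$. By Theorem \ref{Th-quoted}(1), $\Omega$ is a unit disc. Its centre is the only critical point of $u$, so it is the origin, and $u=u_0$.

\step{Second step: The linearized problem}
It suffices to show that $u=u_0+t(\cT_0(u)-u_0)$ has no solution $u\neq u_0$ near $u_0$ with $t\in[0,1]$. Suppose that $u_n\to u_0$ are such solutions, with $t_n\to t$. Write $\partial\Omega_n=\{(1+\rho_n(\theta))e^{i\theta}\}$ and
$$
\delta_n=\|\rho_n\|_\infty+|u_n(0)-u_0(0)|.
$$
Then $\delta_n>0$, since otherwise $\cT_0(u_n)=u_0$. Along a subsequence, $\rho_n/\delta_n\to\rho$ weakly$^*$ and $(u_n(0)-u_0(0))/\delta_n\to s$. The functions
$$
\frac1{\delta_n}\int_0^{2\pi}\!\!\int_1^{1+\rho_n(\theta)}G_0(\xi-re^{i\theta})\,r\,dr\,d\theta
$$
converge locally uniformly, and in $C^1$ near $0$, to $S\rho(\xi)=\int_0^{2\pi}G_0(\xi-e^{i\theta})\rho(\theta)\,d\theta$. Indeed, since $\beta<1$, the singularity of $G_0$ is integrable on circles, uniformly in $\xi$ and in $r$ near $1$. Thus $(u_n-u_0)/\delta_n$ converges locally uniformly to
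$$
\varphi=t\Big(S\rho-S\rho(0)-\xi\cdot\nabla S\rho(0)+s-\kappa\int_0^{2\pi}\rho\Big),\qquad\text{and}\qquad\varphi(0)=s .
$$
Let $\sigma_j=\int_0^{2\pi}G_0(1-e^{i\theta})\cos j\theta\,d\theta$. The radial derivative of $u_0$ on $\partial\D$ is $-\sigma_1$. Since $u_n=0$ on $\partial\Omega_n$, the convergence of $\rho_n/\delta_n$ is uniform and $\sigma_1\rho=\varphi$ on $\partial\D$. In particular $\|\rho\|_\infty+|s|=1$.

\step{Third step: Fourier modes}
By \eqref{sigma}, $0<\sigma_j<\sigma_1$ for $j\ge2$. For these modes the equation reads $\sigma_1\hat\rho_j=t\sigma_j\hat\rho_j$, so $\hat\rho_j=0$. For $j=1$ it reads $\sigma_1\hat\rho_1=t(\sigma_1-\pi|G_0'(1)|)\hat\rho_1$, so $\hat\rho_1=0$. Hence $\rho$ is constant. With $b=\sigma_0-2\pi G_0(1)$ we obtain
$$
s=(\sigma_1-tb)\rho,\qquad (1-t)s+2\pi\kappa t\rho=0 .
$$
If $2\pi\kappa>|b|$, then $(1-t)(\sigma_1-tb)+2\pi\kappa t>0$. So $\rho=s=0$, a contradiction.
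\end{proof}

\subsection{Global continuation}

\begin{pro}\label{Prop-compact}
For $M,\delta>0$, the set of solutions with $\eps\le M$ and $m\ge\delta$ is compact.
\end{pro}
\begin{proof}
Take a sequence of such solutions. By Lemma \ref{Lem-phi}, $\nabla u_n$ is bounded in $C^{0,\alpha}(\R^2)$. Hence each point of $\partial\Omega_n$ is the centre of a square of fixed size in which $\{u_n=0\}$ is a graph of slope at most $\frac12$, and $\Omega_n$ is the region on one side of this graph. Since $|\Omega_n|=\pi$, only a bounded number of these squares can be disjoint. As $\partial\Omega_n$ is connected, $\Omega_n$ stays in a fixed disc, and so $u_n(0)$ is bounded.

The points $p_n$ are bounded as well. This is clear when the centroid is fixed. In the setting \eqref{speed}, $|p_n|\to\infty$ would force the speed to approach $\pm\frac1{2l}\ne V_0$.

Along a subsequence, $(\eps_n,u_n,p_n)\to(\eps,u,p)$. By the description in squares, $\partial\Omega_n$ converges in $C^1$ to a Jordan curve $\partial\Omega$ on which $u=0$ and $|\nabla u|\ge\delta$. If $\eps=0$, then $p=z/2$. If $\eps>0$, the limiting open patches are pairwise disjoint. In both cases Lemma \ref{Lem-phi} shows that $u-\phi$ is affine and that $u>0$ in $\Omega$. Moreover $0\in\Omega$, because $0\in\overline\Omega$ and $\nabla u(0)=0$.

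It remains to see that the closures of the patches are disjoint when $\eps>0$. On the boundary of each patch, $\Psi$ is constant and $\nabla\Psi\ne0$. If two boundaries meet, both coincide near a common point with the same level curve of $\Psi$. Their intersection is then open and closed in each of them, so they are equal. This is impossible for disjoint Jordan domains. Hence $(\eps,u,p)\in\cO$, and it is a solution by continuity.
\end{proof}

\begin{pro}\label{Prop-global}
Let $\cC$ be the connected component of the point street in the set of solutions. Then $\sup_\cC\eps=\infty$ or $\inf_\cC m=0$.
\end{pro}
\begin{proof}
Otherwise $\cC$ is compact, by Proposition \ref{Prop-compact}. The set of solutions is locally compact. By Whyburn's lemma, as in \cite{Rab}, $\cC$ has a bounded relatively open neighbourhood $U$ such that $\overline U\subset\cO$, $\cT(\overline U)$ is relatively compact, and $\partial U$ contains no solution. The degree of $I-\cT(\eps,\cdot,\cdot)$ on the slices of $U$ is then independent of $\eps$. It is $1$ at $\eps=0$ by Proposition \ref{Prop-index}, and it is $0$ for large $\eps$. This is a contradiction.
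\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Apply Proposition \ref{Prop-global}, in the general or in the symmetric setting. The regularity of $\partial D$ follows from Lemma \ref{Lem-phi}(1) and Theorem \ref{Th-quoted}(3).
\end{proof}

\section{Periodic patterns in the Euler equations}\label{Sec3}

From now on we consider the Euler equations in the symmetric setting, with $h>0$. We rescale so that $l=2\pi$, and we use the coordinates $(x,y)=(x_1-\frac a2,x_2)$ on the cylinder, with $a\in\{0,\pi\}$. Up to a constant,
$$
\cG(x,y)=-\frac1{4\pi}\ln(\cosh y-\cos x).
$$
We also multiply the vorticity by $A=|D|$. Thus
$$
-\Delta\Psi=\omega=\one_D-\one_{D^*},\qquad \Psi=\psi-Vy,\qquad D^*=\{(a-x,-y):(x,y)\in D\},
$$
the speed in the former normalization is $V/A$, and $m=\eps^{-1}\min_{\partial D}|\nabla\Psi|$. The function $\Psi$ is even in $x$ and satisfies $\Psi(a-x,-y)=-\Psi(x,y)$. The derivatives of $\psi$ decay like $e^{-|y|}$. Formula \eqref{V} becomes
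\begin{equation}\label{V2}
V=\frac1{4\pi A}\int_D\int_D\frac{\sinh(y+y')}{\cosh(y+y')-\cos(x+x'+a)} .
\end{equation}
Since the closed patches are disjoint, $\overline D\subset\{|x|<\pi\}$, and $\overline D\subset\{y>0\}$ if $a=0$.

\subsection{Monotone streets}
Put $w=-\Psi_x$ and
$$
\Sigma=(0,\pi)\times(0,\infty)\ \text{ if }a=0,\qquad \Sigma=(0,\pi)\times\R\ \text{ if }a=\pi .
$$
Let $\mu$ be the arclength measure on $\partial D\cup\partial D^*$ divided by $|\nabla\Psi|$, so that $\nabla\omega=\mu\nabla\Psi$. The function $w$ is bounded, belongs to $H^1_{\rm loc}$ and vanishes on $\partial\Sigma$. Therefore
\begin{equation}\label{w}
-\Delta w=w\mu,\qquad w=\int_\Sigma G_\Sigma(\cdot,\zeta)\,w(\zeta)\,d\mu(\zeta)\quad\text{in }\Sigma,
\end{equation}
where $G_\Sigma$ is the Dirichlet Green function. We call a regular symmetric street {\it monotone} if $w>0$ in $\Sigma$. In that case
$$
D=\{|x|<g(y),\ y^-<y<y^+\},
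$$
where $g$ is continuous, $0<g<\pi$ on $(y^-,y^+)$, and $g(y^\pm)=0$.

\begin{pro}\label{Prop-mono}
All the streets of $\cC$ are monotone.
\end{pro}
\begin{proof}
Consider the condition that $\partial_1u\le0$ on $\partial\Omega\cap\{\xi_1>0\}$. It is closed, and it holds with strict inequality at the point street. If it holds for $\eps>0$, then by symmetry $w\ge0$ on the support of $\mu$ in $\Sigma$. Since $w\mu=-\partial_x\omega\neq0$, \eqref{w} gives $w>0$ in $\Sigma$, and the inequality is again strict. It remains to show that the condition is open in $\cC$.

Let solutions with $\eps_n>0$ converge to one that satisfies it. We work in the variable $\xi$, in which \eqref{w} has the same form. The limiting curve is symmetric, so it meets the axis at exactly two points, with horizontal tangents. Fix a small $\delta>0$. For large $n$ we have $w_n>0$ on $\partial\Omega_n\cap\{\xi_1\ge\delta\}$. The rest of the right half of $\partial\Omega_n$ consists of two graphs over $(0,\delta)$ of slope at most $1$, on which $|\nabla u_n|\ge m/2$. For $\eta$ on these graphs, comparison with the half plane gives
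$$
G_\Sigma(\xi,\eta)\le\frac1{2\pi}\ln\Big(1+\frac{2\delta}{|\xi_1-\eta_1|}\Big).
$$
The integral of this bound over $0<\eta_1<\delta$ is at most $C\delta$. If $a=\pi$, the corresponding arcs of $\partial D^*$ obey the same estimate. Let $N_n$ be the supremum of the negative part of $w_n$ on the two graphs. Then \eqref{w} gives $N_n\le C\delta N_n$, with $C$ independent of $\delta$ and $n$. Hence $N_n=0$.
\end{proof}

Testing \eqref{w} with $\varphi^2/w$, we find for a monotone street and $\varphi\in H^1\cap C_c(\Sigma)$ that
\begin{equation}\label{stab}
\int|\nabla\varphi|^2-\int\varphi^2d\mu=\int w^2\left|\nabla\frac\varphi w\right|^2\ge0 .
\end{equation}

\begin{lem}\label{Lem-width}
For a monotone street, let $z_0\in\partial D\cap\Sigma$ and $d=\dist(z_0,\partial\Sigma)$. Then
$$
d\le2\sqrt{\pi A}\qquad\text{and}\qquad d\le4\pi\sup_{B_{d/2}(z_0)}|\nabla\Psi| .
$$
\end{lem}
\begin{proof}
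Use \eqref{stab} with $\varphi=(1-|z-z_0|/d')_+$ and let $d'\uparrow d$. This gives $\mu(B_{d/2}(z_0))\le4\pi$. The part of $\partial D$ in this disc has length at least $d$, which proves the second bound. The first follows from the Cauchy--Schwarz inequality and $\int_{\partial D}|\nabla\Psi|=A$.
\end{proof}

\subsection{A priori estimates}
Let $F=(\Psi-c)\one_D+(-\Psi-c)\one_{D^*}$. This function is nonnegative and Lipschitz, and $\nabla F=\omega\nabla\Psi$.

\begin{lem}\label{Lem-id}
A monotone street satisfies
\begin{align}
&\int_{-\pi}^\pi\big(\Psi_y^2-\Psi_x^2+2F\big)(x,y)\,dx=2\pi V^2\quad\text{for every }y,\label{force}\\
&V\int\omega\,e^y\cos x=2\int F\,e^y\cos x,\label{moment}
\end{align}
where the last two integrals are over the cylinder. If $a=0$, then $V\ge\frac A{4\pi}$ and $\Psi_y(0,0)\ge V$.
\end{lem}
\begin{proof}
The tensor $\Pi=\nabla\Psi\otimes\nabla\Psi+(F-\frac12|\nabla\Psi|^2)I$ is divergence free. So $\int\Pi_{22}\,dx$ does not depend on $y$, and letting $y\to\infty$ gives \eqref{force}.

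The field $e=e^y(\sin x,\cos x)$ is conformal, so $\operatorname{div}(\Pi e)=2Fe^y\cos x$. As $y\to+\infty$,
$$
\psi=\text{const}+Be^{-y}\cos x+O(e^{-2y}),\qquad B=\frac1{2\pi}\int\omega\,e^y\cos x,
$$
and the expansion can be differentiated. The flux of $\Pi e$ through a horizontal circle therefore tends to $2\pi VB$ as $y\to+\infty$. It tends to $0$ as $y\to-\infty$. This proves \eqref{moment}.

Let $a=0$ and $b(x)=\psi_y(x,0)$. Then $b\ge0$ by the maximum principle, $\int b=A$, and $b$ is nonincreasing on $[0,\pi]$ because $w>0$. At $y=0$, \eqref{force} reads $\int b^2=2V\int b$. Hence $2VA\ge A^2/2\pi$ and $b(0)\ge2V$.
\end{proof}

For $\delta>0$, let $\cM_\delta$ be the set of monotone streets such that either $a=0$ and the centroid has height at least $\delta$, or $a=\pi$ and $V\ge\delta A$. In both cases $V\ge c_\delta A$ with $c_\delta>0$.

\begin{pro}\label{Prop-small}
If $D_n\in\cM_\delta$ and $A_n\to0$, then $\diam D_n\to0$ and $m_n\to\frac12$.
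\end{pro}
\begin{proof}
We drop the index $n$. The constants $C$ and $c_i$ are positive and depend only on $\delta$.

\step{First step: $D$ contains a disc of area comparable to $A$}
Let $d_A=2\sqrt{\pi A}$. Since $g$ is continuous and $g(y^+)=0$, Lemma \ref{Lem-width} shows that $g\le d_A$ everywhere if $a=\pi$, and for $y>d_A$ if $a=0$. We also have $|\nabla\psi|\le C\sqrt A$. As $V$ is the mean of $\psi_y$ over $D$, it follows that $|\nabla\Psi|\le C\sqrt A$. The inradius of $D$ is at most $\eps$, so $\max F\le CA$.

If $a=\pi$, identity \eqref{moment} reads
$$
V\int_D\cos x\cosh y=2\int_DF\cos x\sinh y .
$$
Since $\cos x\ge\frac12$ on $D$, we get $V\le4\max F$. If $a=0$, it reads
$$
V\int_D\cos x\sinh y=2\int_DF\cos x\cosh y .
$$
Every horizontal slice contributes a nonnegative amount to the left-hand integral, and $\cos x\ge\frac12$ for $y>d_A$. Using $\int_D\sinh y\ge\delta A$ and $\cosh y\le1+\sinh y$, we find for small $A$ that
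$$
\int_D\cos x\sinh y\ge\frac12\Big(\int_D\sinh y-A\sinh d_A\Big)\ge c_1\int_D\cosh y .
$$
So in both cases
\begin{equation}\label{fat}
c_\delta A\le V\le C\max F\le CA .
\end{equation}
The maximum of $F$ on $D$ is attained at a point $z_*=(0,t)$. By \eqref{fat} and the gradient bound, $D\supset B_{r_*}(z_*)$ with $r_*=c_2\sqrt A$.

If $a=0$, then $t\ge r_*$ and the integrand in \eqref{V2} is positive. If moreover $t\le1$, it is at least $c_3/t$ on $B_{r_*/2}(z_*)\times B_{r_*/2}(z_*)$. Then $V\ge c_4A/t$, and \eqref{fat} gives $t\ge c_5$. Consequently, in both cases there is a fixed $r_0\in(0,\frac14)$ such that $B_{2r_0}(z_*)$ meets no patch other than $D$.

\step{Second step: The diameter tends to $0$}
With $G_0=-\frac1{2\pi}\ln|\cdot|$, write
\begin{equation}\label{split}
\Psi=G_0*\one_{D\cap B_{2r_0}(z_*)}+\Psi_1,\qquad|\nabla\Psi_1|\le CA\quad\text{in }B_{r_0}(z_*).
\end{equation}
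Fix $r\le r_0$ and suppose that $y^+-y^-\ge2r$ along a subsequence. Then $\overline D$ contains a vertical segment of length $r$ with endpoint $z_*$. The first term in \eqref{split} is at least $\frac12r_*^2\ln\frac1{r_*}$ at $z_*$, while its mean over the segment is at most $C(r)A$. Hence $\Psi$ oscillates on the segment by at least $c_6A\ln\frac1A-C(r)A$. This contradicts $0\le\Psi-c\le CA$. Thus $y^+-y^-\to0$. In particular $y^->d_A$ if $a=0$, so $g\le d_A$ everywhere and $\diam D\to0$.

\step{Third step: $D$ is almost a disc}
Now \eqref{split} holds with the whole of $D$ in the first term. Integrating by parts, and symmetrizing the double integral that comes from $G_0$, we obtain
$$
2\int_DF=-\int_D(z-z_*)\cdot\nabla\Psi=\frac{A^2}{4\pi}+O(A^2\diam D).
$$
On $D$, the function $F$ is the torsion function. By Theorem \ref{Th-quoted}(2), there are points $z'$ such that $\Omega'=(D-z')/\eps$ satisfies $|\Omega'\triangle\D|\to0$. By \eqref{split},
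$$
\tilde u(\xi):=\eps^{-2}\big(\Psi(z'+\eps\xi)-c\big)=u_0(\xi)+k+o(1)\quad\text{in }C^1_{\rm loc},
$$
where $k$ is a constant depending on $n$. The set $\Omega'$ is a component of $\{\tilde u>0\}$. If $k$ stayed below a negative number along a subsequence, $\Omega'$ would miss a fixed annulus in $\D$. If $k$ stayed above a positive number, $\Omega'$ would contain a fixed disc larger than $\D$. Both are impossible, so $k\to0$. Therefore $\partial\Omega'$ converges to $\partial\D$, where $|\nabla u_0|=\frac12$.
\end{proof}

\begin{pro}\label{Prop-bound}
The diameter of $D$ is bounded on $\cM_\delta$.
\end{pro}
\begin{proof}
The kernel $\nabla\cG+(0,\frac1{4\pi}\operatorname{sign}y)$ is integrable on the cylinder. Let $E$ be its convolution with $\omega$. Then $|E|\le C$ and
$$
\nabla\Psi=(0,U(y))+E,\qquad U'(y)=-\frac1{2\pi}\int_{-\pi}^\pi\omega\,dx .
$$
On each horizontal circle $F$ vanishes somewhere, so $F\le2\pi\max|\Psi_x|$ there. On the circle through a maximum point of $\Psi$ in $D$, we have $|U|\le C$. Hence \eqref{force} gives $V\le C$, and so $A$ is bounded.

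Suppose that $y_n^+-y_n^-\to\infty$. Since $A_n$ is bounded, there are $t_n$ and $L_n\to\infty$ such that
$$
[t_n-L_n,t_n+L_n]\subset(y_n^-,y_n^+),\qquad\int_{|y-t_n|<L_n}|\omega_n|\to0 .
$$
Then $\nabla\Psi_n=(0,U_n(t_n))+o(1)$ uniformly for $|y-t_n|\le1$. Since $\Psi_n=c_n$ at points of both heights $t_n\pm1$, we get $U_n(t_n)\to0$. So $\nabla\Psi_n$ and $F_n$ tend to $0$ on $\{y=t_n\}$, and \eqref{force} gives $V_n\to0$. Hence $A_n\to0$, which contradicts Proposition \ref{Prop-small}.
\end{proof}

We call a monotone street {\it wide} if $y^-\ge1$ and $\min_x\Psi_y(x,0)>y^+\max_x|\Psi_{xx}(x,0)|$.

\begin{lem}\label{Lem-wide}
Let $\delta=\frac1{8\pi}$. If $h$ is larger than an absolute constant and the width is fixed, then all the streets of $\cC$ belong to $\cM_\delta$ and are wide.
\end{lem}
\begin{proof}
If a street of $\cC$ belongs to $\cM_\delta$, Proposition \ref{Prop-bound} gives $|y^\pm-\frac h2|\le C$, with $C$ independent of $h$. The formula for $\cG$ then yields
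$$
V=\frac A{4\pi}\big(1+O(e^{-h})\big),\qquad\Psi_y(x,0)=\frac A{4\pi}\big(1+O(e^{-h/2})\big),\qquad\Psi_{xx}(x,0)=O(Ae^{-h/2}).
$$
So the street is wide for large $h$. If $a=0$, membership in $\cM_\delta$ is automatic. If $a=\pi$, the first estimate shows that the continuous function $V/A$ never equals $\delta$ on $\cC$. It exceeds $\delta$ at the point street, and hence on all of $\cC$.
\end{proof}

\subsection{Stagnation points}
We call a function on $[0,\infty)$ {\it unimodal} if it is nondecreasing up to some point, possibly $0$ or $\infty$, and nonincreasing afterwards.

\begin{lem}\label{Lem-count}
Consider a monotone street with $V>0$.
\begin{enumerate}
\item If $a=\pi$, then $\Psi(0,\cdot)$ decreases on $[y^+,\infty)$. On $(-\infty,y^-]$ it first decreases and then increases.
\item If $a=0$ or the street is wide, then $\Psi(0,\cdot)$ and $\Psi(\pi,\cdot)$ are unimodal on $[0,\infty)$.
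\end{enumerate}
\end{lem}
\begin{proof}
\step{First step: Outside the patches}
There the function $\Psi_x-i\Psi_y$ is holomorphic, and it tends to $iV$ at both ends of the cylinder. It has winding number $-1$ along each of the two patch boundaries. By the argument principle, it has exactly two zeros, counted with multiplicity.

Let $a=\pi$. Since $\Psi_y(0,y^-)>0$ and $\Psi_y\to-V$ at infinity, there is a zero $(0,y_s)$ with $y_s<y^-$. The other zero is $(\pi,-y_s)$. This proves (1). If the street is wide, then $y_s<0$, because $\Psi_y(0,0)>0$.

Let $\Gamma$ be the path that goes from $(0,0)$ to $(\pi,0)$ and then up the line $x=\pi$. If $a=0$, then $\Psi_x=0$ on $\Gamma$, and $\Psi_y$ is positive at $(0,0)$ and negative far up. A zero on $\Gamma$ other than $(\pi,0)$ has a distinct mirror image, and a zero at $(\pi,0)$ is multiple by symmetry. So there is exactly one zero on $\Gamma$, and none on the axis $x=0$ outside $D$.

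Thus, under either hypothesis of (2), $\Psi_y$ changes sign exactly once along $\Gamma$, from positive to negative. In particular $\Psi(\pi,\cdot)$ is unimodal. Moreover, all critical points of $\Psi(0,\cdot)$ on $[0,\infty)$ lie in $D$.

\step{Second step: Inside the patch}
Suppose that $(0,y_1)$ and $(0,y_2)$ are critical points in $D$, and choose $y_0$ with $y_1<y_0<y_2$. The angular derivative
$$
R=x\Psi_y+(y-y_0)w
$$
solves $-\Delta R=R\mu$ in $\Sigma^+=(0,\pi)\times(0,\infty)$. It vanishes for $x=0$ and is negative for large $y$. On $\Gamma$ we have $R=x\Psi_y$, except on the horizontal part of $\Gamma$ for a wide street, where both $R$ and $x\Psi_y$ are positive for $x>0$. So along $\Gamma$, all points with $R>0$ precede all points with $R<0$.

By Hopf's lemma, $w_x(0,y_i)>0$. Hence $R(x,y_1)<0<R(x,y_2)$ for small $x>0$. Let $N_1$ and $N_2$ be the components of $\Sigma^+\cap\{R\ne0\}$ that contain these two short segments. We claim that each $\partial N_i$ contains a point $P_i\in\Gamma$ with $R(P_i)\ne0$.

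This is clear if $N_i$ is unbounded. If $N_i$ is bounded and the claim fails, then $\varphi=(|R|-\eta)_+\one_{N_i}$ has compact support in $\Sigma^+$ for each $\eta>0$. Testing the equation for $R$ with $\varphi$ shows that the left-hand side of \eqref{stab} equals $\eta\int\varphi\,d\mu$, which tends to $0$ with $\eta$. By Fatou's lemma, $R/w$ is a nonzero constant in $N_i$. This is impossible, since $\partial N_i$ contains a point of $\Sigma^+$, where $R=0<w$.

We can therefore join $(0,y_i)$ to $P_i$ inside $N_i$. The endpoints lie on $\partial\Sigma^+$ in the order $(0,y_2)$, $(0,y_1)$, $P_2$, $P_1$. The two arcs must then intersect, a contradiction. So $\Psi(0,\cdot)$ has only one critical point on $[0,\infty)$, and it is unimodal.
\end{proof}

\section{The limiting street}\label{Sec4}

\subsection{Passing to the limit}
Let $\cC$ be given by Proposition \ref{Prop-global} in the symmetric setting. We fix the width in cases (1) and (2) of Theorem \ref{Th2}, and the speed in case (3). By Proposition \ref{Prop-mono}, and Lemma \ref{Lem-wide} in case (1), all its streets belong to some $\cM_\delta$. By Proposition \ref{Prop-bound}, their diameters and areas are bounded. The heights $y^\pm$ are bounded too. In case (3) this follows from \eqref{V2}, since $0<V/A<\frac1{4\pi}$ is fixed.

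By Proposition \ref{Prop-global}, there is a sequence in $\cC$ with $m_n\to0$. By Proposition \ref{Prop-small}, its areas stay away from $0$. Along a subsequence,
$$
A_n\to A>0,\qquad V_n\to V>0,\qquad c_n\to c,\qquad y_n^\pm\to y^\pm,
$$
and $\nabla\Psi_n\to\nabla\Psi$ uniformly, with $\Psi_n\to\Psi$ locally uniformly. We have $\Psi(0,y^\pm)=c$ and
\begin{equation}\label{between}
\Psi(\pi,y)\le c\le\Psi(0,y)\qquad\text{for }y^-\le y\le y^+ .
\end{equation}
Define
$$
D=\{|x|<\pi,\ y^-<y<y^+,\ \Psi>c\},\qquad Z=\{|x|\le\pi,\ y^-\le y\le y^+,\ \Psi=c,\ \nabla\Psi=0\}.
$$

\begin{pro}\label{Prop-limit}
We have $w>0$ in $\Sigma$ and $\one_{D_n}\to\one_D$ in $L^1$. The set $D$ is a street, $Z$ is not empty, and $\partial D\setminus Z$ is analytic.
\end{pro}
\begin{proof}
The function $w$ is nonnegative and superharmonic in $\Sigma$. Suppose that it vanishes identically. By \eqref{between}, $\Psi$ is then constant on each of the strips $y^-\le\pm y\le y^+$. It is harmonic outside them and belongs to $W^{2,2}_{\rm loc}$, so it is an affine function of $y$. Its slope at infinity is $-V\ne0$, while $y^+-y^-\ge A/2\pi>0$. This is a contradiction, so $w>0$ in $\Sigma$.

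Hence $\{\Psi=c\}\cap\Sigma$ is a null set. Since $D_n=\{|x|<\pi,\ y_n^-<y<y_n^+,\ \Psi_n>c_n\}$, we get convergence in $L^1$, and the equation $\operatorname{div}(\omega\nabla^\perp\Psi)=0$ passes to the limit. The points of $\partial D_n$ where $|\nabla\Psi_n|$ is smallest accumulate at a point of $Z$.

By \eqref{between}, the points of $\partial D$ with $|x|=\pi$ belong to $Z$. Near a point of $\partial D\setminus Z$, the set $\{\Psi=c\}$ is a $C^{1,\alpha}$ arc, and by monotonicity $D$ is the side where $\Psi>c$. The same description holds for $D^*$. So on the other side $\omega$ is locally constant, equal to $0$ or $-1$, and Theorem \ref{Th-quoted}(3) applies.
\end{proof}

The monotonicity statements of Lemma \ref{Lem-count}, in their non-strict form, pass to the limit. So do the bounds of Lemma \ref{Lem-width} and, for $a=0$, the inequality $\Psi_y(0,0)\ge V$.

\subsection{Blow-up at the singular points}
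Let $z_0=(x_0,y_0)\in Z$ with $x_0\ge0$. Since $w>0$ in $\Sigma$, we have $z_0\in\partial\Sigma$. If $a=0$, then $z_0\neq(0,0)$. We use coordinates $(X,Y)$ centred at $z_0$ and set
$$
\Psi_r(X,Y)=r^{-2}\big(\Psi(z_0+r(X,Y))-c\big).
$$
We first leave aside the point $z_0=(\pi,0)$ in the case $a=0$. There remain three cases, and we attach a harmonic polynomial $P$ to each:
\begin{itemize}
\item[(a)] $x_0=0$, and $P=\frac12(Y^2-X^2)$;
\item[(b)] $x_0=\pi$, and $P=\frac12(X^2-Y^2)$;
\item[(c)] $a=0$, $y_0=0$, $0<x_0<\pi$, and $P=-XY$.
\end{itemize}
In case (b) we have $y^-<y_0<y^+$, because $\Psi(\pi,y_0)<\Psi(0,y_0)$ and $\Psi(0,y^\pm)=c$. In case (c) we have $y^-=c=0$. In each case $\Sigma$ is a half plane near $z_0$, and $s=-\partial_XP$ is the distance to its boundary.

\begin{pro}\label{Prop-corner}
In cases (a), (b) and (c) there is a function $\tau(r)\to+\infty$ such that $\Psi_r/\tau(r)\to P$ in $C^1_{\rm loc}(\R^2)$ as $r\to0$.
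\end{pro}
\begin{proof}
The function $\Psi_r$ is even in $X$ in cases (a) and (b), and odd in $Y$ in case (c). By Lemma \ref{Lem-bmo}, there is $\tau(r)$ such that $\Psi_r-\tau(r)P$ is bounded in $W^{2,4}_{\rm loc}$. We must show that $\tau(r)\to+\infty$. Set
$$
\Lambda(r)=\frac2{\pi r^3}\int_{\partial B_r(z_0)\cap\Sigma}s\,w .
$$
Then $\Lambda(r)>0$ and $\Lambda(r)=\tau(r)+O(1)$. Testing $\Delta w$ with $s$ times a radial cut-off gives, for almost every small $r$,
\begin{equation}\label{Lambda}
\Lambda'(r)=\frac2{\pi r^3}\int_{B_r(z_0)\cap\Sigma}s\,\Delta w\le0 .
\end{equation}
So $\Lambda(r)$ has a limit $\Lambda_0\in(0,\infty]$ as $r\to0$. Suppose that $\Lambda_0$ is finite. Then $\Psi_r$ converges in $C^1_{\rm loc}$, along a sequence, to a function $\Psi_0\in W^{2,4}_{\rm loc}$.

The function $w_0=-\partial_X\Psi_0$ is nonnegative and superharmonic in $\{s>0\}$, and it vanishes on $\{s=0\}$. Its associated function $\Lambda$ is constant, equal to $\Lambda_0$. By \eqref{Lambda}, $w_0$ is harmonic, and therefore $w_0=\Lambda_0s$. Consequently
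$$
\Psi_0=\Lambda_0P+f(Y),\qquad f(0)=f'(0)=0,
$$
and $\omega_0=-\Delta\Psi_0=-f''(Y)$ does not depend on $X$.

Let $H$ be the limit of the rescaled strips $\{y^-<y<y^+\}$. It is the whole plane or a half plane bounded by $\{Y=0\}$. By the definition of $D$, almost everywhere,
$$
\omega_0\le0\ \text{ on }\{\Psi_0<0\},\qquad\omega_0=1\ \text{ on }\{\Psi_0>0\}\cap H .
$$
It follows that $\Psi_0$ cannot take both signs on a horizontal line in $H$. Indeed, it would then do so on all nearby lines, and $\omega_0$ would depend on $X$.

In case (c), $\Psi_0$ takes both signs on every line $Y=\text{const}>0$. In case (a), $\Psi_0<0$ for large $|X|$, so $f''\ge0$ and $f\ge0$. Then $\Psi_0(0,Y)>0$ for $Y\ne0$, and again both signs occur. In case (b), $H=\R^2$ and $\Psi_0>0$ for large $|X|$, so $f''=-1$. Then $\Psi_0(0,Y)<0$ for $Y\neq0$, and both signs occur. Each case is contradictory, so $\Lambda_0=\infty$.
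\end{proof}

At the remaining point, four patches meet and the limit is different.

\begin{pro}\label{Prop-four}
If $a=0$ and $z_0=(\pi,0)\in Z$, then $\Psi_r$ converges in $C^1_{\rm loc}$ to the function $\Psi_*$ that is odd in $Y$ and satisfies
$$
\Psi_*=\tfrac12Y(|X|-Y)\ \text{ for }0\le Y\le|X|,\qquad\Psi_*=\tfrac14(X^2-Y^2)\ \text{ for }Y\ge|X| .
$$
\end{pro}
\begin{proof}
Here $y^-=c=0$, and $\Psi_r$ is even in $X$ and odd in $Y$. No nonzero homogeneous harmonic polynomial of degree two has both parities. So $\Psi_r$ is bounded in $W^{2,4}_{\rm loc}$, by Lemma \ref{Lem-bmo}. For $Y>0$ and near $z_0$ we have $-\Delta\Psi=\one_{\{\Psi>0\}}$.

\step{First step: Classification of the limits}
Let $B^+$ and $S^+$ be the upper unit half disc and half circle. Following \cite{MW}, consider the Weiss functional
$$
\mathcal W(r)=\int_{B^+}\big(|\nabla\Psi_r|^2-2(\Psi_r)_+\big)-2\int_{S^+}\Psi_r^2 .
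$$
Since $\Psi_r=0$ on $\{Y=0\}$, an integration by parts gives
$$
\mathcal W'(r)=\frac2r\int_{S^+}(\partial_\nu\Psi_r-2\Psi_r)^2 .
$$
As $\mathcal W$ is bounded, every limit $\Psi_0$ of $\Psi_r$ is homogeneous of degree two. It solves $-\Delta\Psi_0=\one_{\{\Psi_0>0\}}$ for $Y>0$, and $\mathcal W(0+)=-\int_{B^+}(\Psi_0)_+$.

For $Y>0$, the function $\Psi_0$ is nondecreasing in $|X|$. So it is positive exactly on $\{0<Y<k|X|\}$, for some $k\in[0,\infty]$. If $k=0$, then $\Psi_0$ is harmonic and vanishes by parity. If $k=\infty$, the parities give $\Psi_0=-Y^2/2$, which is not positive. Otherwise $\Psi_0=\frac12Y(k|X|-Y)$ for $0<Y<k|X|$, and $\Psi_0=B(X^2-Y^2)$ for $Y>k|X|$. Continuity of $\Psi_0$ and $\nabla\Psi_0$ forces $k=1$ and $B=\frac14$. Thus $\Psi_0$ is $0$ or $\Psi_*$, and the value $\mathcal W(0+)$ decides which. Hence either $\Psi_r\to\Psi_*$ or $\Psi_r\to0$.

\step{Second step: The limit is not zero}
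Suppose that $\Psi_r\to0$, so that $\nabla\Psi(z)=o(|z-z_0|)$. By the second bound of Lemma \ref{Lem-width}, $\partial D$ avoids the sector $\{X<0,\ |X|/3\le Y\le3|X|\}$ near $z_0$. This sector is not contained in $D$, since otherwise $\Delta\Psi_r=-1$ on it. So $\Psi\le0$ on the sector and, by monotonicity, on the whole cone $\{Y>|X|/3\}$ near $z_0$.

In this cone $-\Psi$ is harmonic, and it is positive because $w>0$. We compare it with the homogeneous positive harmonic function of the smaller cone $\{Y>|X|/2\}$. That function has degree $\pi/(2\arctan2)<2$. This contradicts $\Psi=o(|z-z_0|^2)$.
\end{proof}

\subsection{Main result}
\begin{proof}[Proof of Theorem \ref{Th2}]
The gradients of $P$ and of $\Psi_*$ vanish only at the origin. We apply Propositions \ref{Prop-corner} and \ref{Prop-four} on annuli. They show that each $z_0\in Z$ is an isolated critical point, so $Z$ is finite. They also show that near $z_0$ the set $\{\Psi=c\}$ consists of arcs that are $C^1$ up to $z_0$, one tangent to each ray of $\{P=0\}$ or $\{\Psi_*=0\}$.

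Hence $z_0$ is a corner of $D$. The angle is $\frac\pi2$ in cases (a), (b) and (c), and $\frac\pi4$ in the case of Proposition \ref{Prop-four}. In case (a), $z_0$ is a tip or a neck, and $y_0$ is a strict local minimum of $\Psi(0,\cdot)$. In case (b), $D$ touches $D+2\pi$, and $y_0$ is a strict local maximum of $\Psi(\pi,\cdot)$.

If $\Psi(0,y)=c$ for some $y\in(y^-,y^+)$, then $(0,y)\in Z$ by \eqref{between}, and this point is a neck. So if there is no neck, $D=\{|x|<g(y),\ y^-<y<y^+\}$ with $g$ continuous and positive, and $D$ is a Jordan domain. Together with Proposition \ref{Prop-limit}, this proves the general statements. It remains to locate the corners.

\step{Cases (1) and (2)}
By Lemmas \ref{Lem-wide} and \ref{Lem-count}(2), $\Psi(0,\cdot)$ and $\Psi(\pi,\cdot)$ are unimodal on $[0,\infty)$. So (a) does not occur, and (b) occurs for at most one $y_0$. If $y^->0$, which always holds in case (1), then $Z=\{(\pm\pi,y_0)\}$, since $Z\ne\emptyset$.

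Suppose that $a=0$ and $y^-=0$. Then $c=0=\Psi(\pi,0)$. A unimodal function cannot take its initial value again at a strict local maximum, so (b) does not occur. Hence $Z\subset\{y=0\}$. By Hopf's lemma for $w$, the function $\Psi_y(x,0)$ is strictly decreasing on $[0,\pi]$, and it is positive at $0$. So $Z=\{(\pm x_0,0)\}$ for a single $x_0\in(0,\pi]$. The patches $D$ and $D^*$ share the segment between these two points, and the angle is $\frac\pi4$ exactly when $x_0=\pi$.

\step{Case (3)}
Assume that there is no neck. By Lemma \ref{Lem-count}(1), the upper tip is not a corner, so the only possible corner on $x=0$ is the lower tip.

Let $(\pi,y_0)\in Z$. By symmetry, $-y_0$ is a strict local minimum of $\Psi(0,\cdot)$, with value $-c$. By Lemma \ref{Lem-count}(1), $-y_0<y^+$. Suppose that $-y_0>y^-$. Then for large $n$ the line $y=y_0$ meets both $D_n$ and $D_n^*$. Along this line $\Psi_n$ decreases from $c_n$ to $-c_n$, so $c\ge0$. On the other hand, \eqref{between} gives $-c\ge c$. So $c=0$ and $(0,-y_0)$ is a neck, contrary to our assumption.

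Hence $-y_0\le y^-$. By Lemma \ref{Lem-count}(1), $\Psi(0,\cdot)$ has at most one strict local minimum in $(-\infty,y^-]$. So there is at most one pair of lateral corners. If the lower tip is also a corner, then $-y_0=y^-$, and the lateral corners of $D$ are tips of patches of the opposite row. Since $Z\ne\emptyset$, we obtain the three types in the statement.
\end{proof}

\appendix

\section{Properties of the kernels}\label{ApA}
The Fourier coefficients used in Proposition \ref{Prop-index} are classical. For $j\ge1$,
\begin{equation}\label{sigma}
\sigma_j=\frac1{2j}\quad(\beta=0),\qquad
\sigma_j=\frac{2\pi\,\Gamma(1-\beta)}{\Gamma(\frac\beta2)\Gamma(1-\frac\beta2)}\,\frac{\Gamma(j+\frac\beta2)}{\Gamma(j+1-\frac\beta2)}\quad(0<\beta<1).
\end{equation}
Both sequences are positive and strictly decreasing.

\begin{proof}[Proof of Lemma \ref{Lem-phi}]
Let $d(\xi)=\dist(\xi,\frac l\eps\Z)$, with $d(\xi)=|\xi|$ if $\eps=0$. Summing the series for $\nabla\cG$, or using the closed formula in the Euler case, we find
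$$
|\nabla^j\cK_\eps(\xi)|\le C\big(1+d(\xi)^{-1-\beta-j}\big),\qquad j=0,1 .
$$
Let $|\xi-\xi'|\le1$. Distinguishing whether or not $|\xi-\xi'|\le d(\xi)/2$, we deduce that
$$
|\cK_\eps(\xi)-\cK_\eps(\xi')|\le C|\xi-\xi'|^\alpha\big(1+d(\xi)^{-1-\beta-\alpha}+d(\xi')^{-1-\beta-\alpha}\big).
$$
The translates of $\Omega$ by $\frac l\eps\Z$ are disjoint, so $|\{\eta\in\Omega:d(\xi\pm\eta)<r\}|\le\pi r^2$ for all $\xi$ and $r$. Since $1+\beta+\alpha<2$, this proves (1).

The same bound gives uniform integrability, and $\cK_{\eps_n}\to\cK_\eps$ away from the singularities. If $\eps=0$, the disjointness hypothesis means that $2p\notin l\Z$. The second term of $\nabla\phi_n$ is then $O(\eps_n^{1+\beta})$ on bounded sets. This proves (3).

For the logarithmic kernel, (2) is clear. For the other two kernels, $\Delta G>0$ away from $0$, and $rG'(r)\to0$ at infinity. Hence, if $|q|\le1$, $q=1$ on $B_r(x)$ and $q\not\equiv1$, then
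$$
\Delta(G*q)(x)=2\pi rG'(r)+\int_{|y|>r}\Delta G(y)\,q(x-y)\,dy=\int_{|y|>r}\Delta G(y)\big(q(x-y)-1\big)\,dy<0 .
$$
This proves (2) after rescaling.
\end{proof}

\section{Potential theory}\label{ApB}
We use the following published results.

\begin{theo}\label{Th-quoted}\
\begin{enumerate}
\item {\rm(\cite{Fraenkel,GPSY})} Let $\Omega$ be a bounded simply connected $C^1$ domain, and let $G_0$ be $-\frac1{2\pi}\ln|\cdot|$ or $|\cdot|^{-\beta}$ with $0<\beta<1$. If $G_0*\one_\Omega$ is constant on $\partial\Omega$, then $\Omega$ is a disc.
\item {\rm(\cite{BDV})} There is a constant $c_0>0$ with the following property. If $\Omega\subset\R^2$ is open with $|\Omega|=\pi$, and $f\in H^1_0(\Omega)$ solves $-\Delta f=1$, then
$$
\frac\pi8-\int_\Omega f\ge c_0\inf_{z}|\Omega\triangle B_1(z)|^2 .
$$
\item {\rm(\cite{KNS})} Let $u$ be $C^1$ near a $C^1$ arc on which $u=0$ and $\nabla u\ne0$. Assume that on each side $u$ is $C^2$ up to the arc and solves $\Delta u=f_\pm(x,u)$, with $f_\pm$ analytic. Then the arc is analytic.
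\end{enumerate}
\end{theo}

We apply (3) to the Euler and QGSW equations, as is done for rotating patches in \cite{HMW}. In our applications the arc is $C^{1,\alpha}$ and $\Delta u$ is H\"older continuous up to the arc from each side. The $C^2$ hypothesis then follows from the Schauder estimates for transmission problems.

The last lemma is standard in the theory of obstacle-type problems.

\begin{lem}\label{Lem-bmo}
Let $u$ be $C^1$ near $0$, with bounded Laplacian and $u(0)=|\nabla u(0)|=0$. There are homogeneous harmonic polynomials $P_r$ of degree two such that $r^{-2}u(r\,\cdot)-P_r$ is bounded in $W^{2,4}_{\rm loc}(\R^2)$ as $r\to0$. If $u$ is even or odd in a coordinate, so is $P_r$.
\end{lem}
\begin{proof}
By the Calder\'on--Zygmund theory, $\nabla^2u$ has bounded mean oscillation near $0$. Let $\nabla^2P_r$ be the trace-free part of the mean of $\nabla^2u$ over $B_r(0)$. By the John--Nirenberg inequality, the Hessian of $r^{-2}u(r\,\cdot)-P_r$ is bounded in $L^4_{\rm loc}$. This function and its gradient vanish at $0$, so Morrey's inequality controls the lower order terms. The parities follow from the definition of $P_r$.
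\end{proof}

\end{document}
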